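\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\I}{\mathcal I}
\newcommand{\hX}{\widehat X}
\newcommand{\eps}{\varepsilon}
\newcommand{\Van}{\operatorname{Van}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\pr}{\operatorname{pr}}

\title[A necessary and sufficient isotopy theorem]{A necessary and sufficient isotopy theorem for non-proper maps on singular varieties and algebraicity of bifurcation sets}
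\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a polynomial map $f:X\to\C^m$ on an arbitrary affine variety. \DH inh and Jelonek proved that its bifurcation set $B(f)$ lies in the set of stratified generalized critical values. We determine $B(f)$ exactly, by means of an isotopy lemma whose hypotheses are necessary as well as sufficient. The map $f$ is locally trivial over an open set if and only if it is so over every algebraic curve, and if and only if its Milnor fibres, including those at infinity, are homeomorphic to the central ones and no loop vanishes in their strata. The fibres may have any dimension and any singularities. We deduce that $B(f)$ is always an algebraic set.
\end{abstract}

\maketitle
\pagestyle{plain}

\section{Introduction}

By a theorem of Ehresmann, a proper submersion of manifolds is a fibre bundle. Thom's first isotopy lemma \cite{Mather,Verdier} extends this to proper maps which are submersive on the strata of a Whitney stratification. A polynomial map $f:X\to\C^m$ on an affine variety $X\subset\C^n$ seldom meets these hypotheses, and one would like to know its \textbf{bifurcation set} $B(f)$, the set of values having no neighborhood over which $f$ is topologically trivial.

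The first difficulty is the lack of properness. For smooth $X$, the set $B(f)$ consists of critical and asymptotic critical values \cite{Rabier,KOS}, but not every such value belongs to it. Exact descriptions are available in special situations: for smooth complex curves as fibres \cite{HaLe,JT}, for smooth real surfaces as fibres \cite{IN2}, and for isolated singularities at infinity \cite{Parusinski}. For submersions, Meigniez \cite{Meigniez} characterized the weaker property of being a Serre fibration and gave conditions for local triviality; see also \cite{IN}.

The second difficulty comes from the singularities of $X$ and of the fibres. Given an affine Whitney stratification $\cS$ of $X$, \DH inh and Jelonek \cite{DJ} defined the set $K(f,\cS)$ of \textbf{stratified generalized critical values} and proved that
\begin{equation}\label{DJinclusion}
B(f)\subset K(f,\cS).
\end{equation}
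Valette \cite{Valette} obtained semialgebraic trivializations, and Dias and Barrera Ramos \cite{DB} replaced $K(f,\cS)$ by the set of stratified $\rho$ non-regular values. These are only upper bounds. They contain all stratified critical values, and for this reason they can be strict for every choice of $\cS$ (Remark \ref{Strict}). Likewise, generic triviality \cite{Verdier} places $B(f)$ inside a proper algebraic set but does not show that $B(f)$ is itself algebraic.

We assume nothing about $X$ and $f$, and we prove the following.
\begin{itemize}
\item An isotopy lemma with necessary and sufficient hypotheses (Theorem \ref{Main}). It replaces \eqref{DJinclusion} by an equality $B(f)=\overline{\Van(f)}$. Here $\Van(f)$ is the set of values at which some Milnor fibre, possibly at infinity, differs topologically from the central one, or at which a loop vanishes.
\item A curve criterion (same theorem): $f$ is locally trivial over an open set as soon as it is locally trivial over the trace of each algebraic curve on that set.
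\item The set $B(f)$ is algebraic (Theorem \ref{Algebraic}).
\end{itemize}
The condition on loops is superfluous if the fibres have isolated singularities or dimension at most $3$ (Corollary \ref{NoLoops}). We do not know whether it can always be dropped. The criterion is topological, and we do not claim an algorithm for checking it.

Instead of integrating vector fields, we construct small homeomorphisms between nearby fibres and assemble them by theorems of Dyer--Hamstrom \cite{DH} and Siebenmann \cite{Sie1}. The main step is to approximate by homeomorphisms the map which collapses a nearby fibre onto the special one. Approximation problems of this kind were studied by Handel \cite{Handel} and Henderson \cite{Henderson}, and the latter showed that a cellular map of polyhedra need not be approximable. We use Bing's shrinking criterion \cite{Daverman}, and the device of gaining control by wrapping around a torus, familiar from \cite{EK,KS}. The use of $h$-cobordisms in equisingularity goes back to L\^e and Ramanujam \cite{LR}, and our vanishing loops are a local form of the vanishing cycles of \cite{Meigniez}.

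Section \ref{Prelim} collects the tools and reduces local triviality to a property of arcs. In Section \ref{Isotopy} we prove the isotopy lemma, up to a proposition which occupies Section \ref{Construction}. Algebraicity is proved in Section \ref{Alg}.

Throughout, varieties may be reducible, $X_y:=f^{-1}(y)$ may be empty, and $\overline A$ is the closure of $A$ in the usual topology. We write $\B(x,\eps)$ for an open ball and $T^k$ for $\R^k/\Z^k$. For compact $L$, the open cone $cL$ is $L\times[0,1)$ with $L\times\{0\}$ collapsed to the vertex $v$; it is a point if $L=\emptyset$. An \textbf{arc at $y$} is a continuous semialgebraic map $\gamma:[0,1]\to\C^m$ with $\gamma(0)=y$. The phrase ``for $0<s\ll\eps\ll1$'' means for all small $\eps>0$ and all $s>0$ small enough in terms of $\eps$.

\section{Intrinsic stratifications and compactified fibres}\label{Prelim}

\subsection{Preliminaries}

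By Hardt's theorem \cite[9.3.2]{BCR}, the target of a continuous semialgebraic map has a finite semialgebraic partition over whose pieces the map is trivial, compatibly with finitely many given semialgebraic subsets of the source. Hence:
\begin{itemize}
\item[(H)] If a finite tuple of subsets of $\R^N$ depends semialgebraically on a parameter, then any topological property of the tuple holds on a semialgebraic set of parameters.
\end{itemize}
We also recall that in a finite semialgebraic partition of the $(\eps,s)$-plane, one piece contains a region
\begin{equation}\label{Region}
\{0<\eps\leqslant\eps_0,\ 0<s<\psi(\eps)\},\qquad \psi\text{ positive and continuous.}
\end{equation}

For a topological manifold $M$ without boundary, let $\I(M)$ be the group of time-one maps of compactly supported isotopies starting at the identity. We shall use the following known results.
\begin{itemize}
\item[(T1)] In a locally compact Hausdorff space, any two open cone neighborhoods with the same vertex are homeomorphic, and the union of an increasing sequence of them is again one \cite{Kwun}.
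\item[(T2)] For any open cover of $M$, the group $\I(M)$ is generated by the groups $\I(O)$, with $O$ in the cover. For compact $C\subset M$, a homeomorphism of $M$ close enough to the identity agrees on $C$ with an element of $\I(M)$ \cite{EK}.
\item[(T3)] The product of $\R$ and a polyhedral homology manifold without boundary is a topological manifold (Cannon and Edwards; see \cite{Cannon,Daverman}). In dimension $\leqslant3$, polyhedral homology manifolds are already manifolds.
\item[(T4)] A proper map between manifolds without boundary of the same dimension $\geqslant5$, whose fibres are contractible polyhedra, is a uniform limit of homeomorphisms \cite{Sie2}.
\item[(T5)] Let $W$ be a compact topological manifold whose boundary is the union of two submanifolds $W_0,W_1$ meeting in their common boundary. Assume that both inclusions $W_l\subset W$ are homotopy equivalences. Then $(W,W_0)\cong(W_0\times[0,1],W_0\times\{0\})$ if $\dim W\geqslant6$ and $W_0\subset W$ is simple \cite[Essay III]{KS}. The same holds if $\dim W\leqslant3$, by \cite[Chapter 10]{Hempel} and Perelman's solution of the Poincar\'e conjecture (see \cite{AFW}). The product of a homotopy equivalence of compact polyhedra with the identity of $T^k$, $k\geqslant1$, is simple \cite{KwSz}.
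\item[(T6)] A map is a weak homotopy equivalence if it is one over each member of an open cover of the target which is closed under non-empty finite intersections \cite{McCord}.
\end{itemize}

\subsection{The intrinsic stratification}

Let $Z$ be homeomorphic to an open subset of a compact polyhedron. An \textbf{$i$-chart} at $z\in Z$ is an open neighborhood homeomorphic to $\R^i\times cL$, with $L$ compact and $z$ corresponding to $(0,v)$. Let $Z^{[i]}$ be the set of points for which $i$ is the largest integer such that an $i$-chart exists, and put $Z^i:=\bigcup_{l\leqslant i}Z^{[l]}$. This is the \textbf{intrinsic stratification} of $Z$.

By \cite{King} (see also \cite[Section 2.10]{Friedman}), $Z^i$ is closed, and each point of $Z^{[i]}$ has arbitrarily small $i$-charts which meet $Z^i$ exactly in $\R^i\times\{v\}$. In particular, $Z^{[i]}$ is a topological $i$-manifold. Open embeddings preserve the intrinsic strata. Therefore $Z^i$ is a subcomplex of any triangulation. If $Z$ is a complex variety, then $Z^{[i]}$ is a union of Whitney strata, so it is empty for odd $i$.

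\subsection{Reduction to arcs}

By stereographic projection, identify $\C^n$ with the complement of a point $\infty$ in the unit sphere $S^{2n}\subset\R^{2n+1}$. Let $J$ be the radial segment of length $1$ going outwards from $\infty$, and set
$$\hX_y:=X_y\cup J,\qquad \hX:=\{(z,y):\ y\in\C^m,\ z\in\hX_y\}.$$
The set $\hX$ is semialgebraic and proper over $\C^m$. The only role of $J$ is to mark the point $\infty$. It is the closure of the set of points of $\hX_y$ having a neighborhood homeomorphic to $\R$, so every homeomorphism $\hX_y\to\hX_t$ carries $X_y$ onto $X_t$. Conversely, $\hX$ is the fibrewise one-point compactification of $X$ with $J$ attached to each fibre. Hence trivializations, and topological equivalences of such families over locally compact bases, extend by the identity of $J$.

Define
$$d(y,t):=\inf_h\ \max_{z\in\hX_y}\|h(z)-z\|\in[0,+\infty],$$
where $h$ runs over all homeomorphisms $\hX_y\to\hX_t$. This function is symmetric and satisfies the triangle inequality. Let $D(f)$ be the set of $y$ such that $d(y,t)$ does not tend to $0$ as $t\to y$.

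\begin{proposition}\label{Arcs}
{\rm(a)} We have $B(f)=\overline{D(f)}$.

{\rm(b)} If $d(y,\gamma(s))\to0$ as $s\to0$ for every arc $\gamma$ at $y$, then $y\notin D(f)$.
\end{proposition}

\begin{proof}
(a) A trivialization near $y$ extends to $\hX$, so $y\notin D(f)$ by uniform continuity. Since $B(f)$ is closed, it contains $\overline{D(f)}$.

Conversely, over a closed ball disjoint from $D(f)$, the projection of $\hX$ is by definition \emph{completely regular} in the sense of \cite{DH}. By the Dyer--Hamstrom theorem \cite{DH}, a completely regular map of compact metric spaces with finite-dimensional target is locally trivial, provided that the homeomorphism groups of its fibres are locally contractible. This is so for compact polyhedra \cite[Theorem 0]{Sie1}. The resulting trivializations preserve $J$, so they restrict to trivializations of $f$.

(b) Let $\eta>0$. Divide $S^{2n}\cup J$ into finitely many semialgebraic sets of diameter less than $\eta$. Apply Hardt's theorem to $\hX\to\C^m$ and the induced partition of $\hX$. We get a finite semialgebraic partition of $\C^m$ such that $d(t,t')\leqslant\eta$ whenever $t,t'$ lie in the same piece. If $Y$ is a piece with $y\in\overline Y$, the curve selection lemma gives an arc at $y$ with $\gamma((0,1])\subset Y$. So $d(y,t')<\eta$ for some $t'\in Y$, and then $d(y,t)<2\eta$ for all $t\in Y$. These pieces cover a neighborhood of $y$.
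\end{proof}

Note that the germ at $0$ of an arc lies in an irreducible complex algebraic curve, since for small $s>0$ its complex coordinates are analytic functions which are algebraic over $\C(s)$.

\section{An isotopy lemma with necessary and sufficient hypotheses}\label{Isotopy}

For $x\in\hX_y$, consider the \textbf{Milnor fibres}
$$F_t(x,\eps):=\hX_t\cap\B(x,\eps).$$
For small $\eps$, the central fibre $F_y(x,\eps)$ is an open cone with vertex $x$ and cone coordinate $\|z-x\|/\eps$ \cite[9.3.6]{BCR}.

\begin{definition}
Consider the following conditions at a point $x\in\hX_y$.
\begin{itemize}
\item[(V1)] For every arc $\gamma$ at $y$, the space $F_{\gamma(s)}(x,\eps)$ is homeomorphic to $F_y(x,\eps)$ for $0<s\ll\eps\ll1$.
\item[(V2)] For all small $\eps$ and all $i$, a loop in $F_y(x,\eps)^{[i]}$ is null-homotopic there whenever it is a uniform limit of null-homotopic loops of the spaces $F_{t_l}(x,\eps)^{[i]}$, for some sequence $t_l\to y$.
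\end{itemize}
The set $\Van(f)$ of \textbf{values with vanishing topology} consists of those $y$ for which (V1) fails at some point of $X_y\cup\{\infty\}$, or (V2) fails at some point of $X_y$.
\end{definition}

Both conditions hold trivially on $J\setminus\{\infty\}$. At $\infty$, condition (V1) asks, for $R$ large and then $s$ small, for a homeomorphism between $X_{\gamma(s)}\cap\{\|z\|>R\}$ and $X_y\cap\{\|z\|>R\}$ under which bounded subsets of $\C^n$ correspond to each other.

\begin{theorem}[Isotopy lemma and its converse]\label{Main}
Let $X\subset\C^n$ be an affine variety, $f:X\to\C^m$ a polynomial map and $U\subset\C^m$ an open set. The following are equivalent:
\begin{itemize}
\item[(i)] $f$ is locally trivial over $U$;
\item[(ii)] for each irreducible algebraic curve $\Gamma\subset\C^m$, the restriction $f^{-1}(\Gamma\cap U)\to\Gamma\cap U$ is locally trivial;
\item[(iii)] $U\cap\Van(f)=\emptyset$.
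\end{itemize}
More precisely, $\Van(f)=D(f)$ and $B(f)=\overline{\Van(f)}$.
\end{theorem}

We prove necessity with (V2) in a uniform form, which will serve again in Section \ref{Alg}. Given $x,\eps,i$, write $S_t:=F_t(x,\eps)^{[i]}$. Let $C_\eta$ be the compact set of points of $S_y$ at distance at least $\eta$ from $\overline{S_y}\setminus S_y$, and let $O_{\eta,\rho}$ be its open $\rho$-neighborhood in $\R^{2n+1}$. In the next condition, each threshold may depend on the preceding choices.
\begin{itemize}
\item[(V2$'$)] For all small $\eps$, all $i$, all $\eta>0$, all small $\rho$ and all $t$ close to $y$, every loop in $S_t\cap O_{\eta,\rho}$ which is null-homotopic in $S_t$ is null-homotopic in $S_y\cup O_{\eta,2\rho}$.
\end{itemize}

\begin{lemma}\label{Necessary}
If $y\notin D(f)$, then {\rm(V1)} and {\rm(V2$'$)} hold at every $x\in\hX_y$. Moreover, {\rm(V2$'$)} always implies {\rm(V2)}.
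\end{lemma}

\begin{proof}
Let $\gamma$ be an arc at $y$, and put $t=\gamma(s)$ with $0<s\ll\eps\ll1$. By Hardt's theorem, the map $(z,s)\mapsto(\|z-x\|,s)$, defined for $z\in\hX_{\gamma(s)}$, is trivial over a region \eqref{Region}. Therefore
\begin{equation}\label{Collar}
\text{the function }\|z-x\|\text{ on }\hX_t\text{ is trivial over }[\eps',\eps]
\end{equation}
for any fixed $\eps'\in(0,\eps)$, once $s$ is small. Take $\eps'=\eps/8$ and a homeomorphism $h:\hX_y\to\hX_t$ moving points by less than $\eps/8$. Then $\Omega:=h(F_y(x,\eps/2))$ is an open cone with vertex $h(x)\in F_t(x,\eps/8)$, and
$$F_t(x,3\eps/8)\subset\Omega\subset F_t(x,5\eps/8).$$
Stretching the collar \eqref{Collar}, we write $F_t(x,\eps)$ as an increasing union of copies of $\Omega$, all with vertex $h(x)$. By (T1), $F_t(x,\eps)\cong\Omega\cong F_y(x,\eps)$. This is (V1).

Next let $\rho<\eps$ be so small that $O_{\eta,2\rho}\subset\B(x,\eps)$. For $t$ close to $y$, choose a homeomorphism $h:\hX_t\to\hX_y$ moving points by less than $\rho$. A loop $\lambda$ as in (V2$'$) is linearly homotopic in $O_{\eta,2\rho}$ to the loop $h\circ\lambda$, which lies in $S_y$ and is null-homotopic in $F_y(x,2\eps)^{[i]}$. By the conic structure, $h\circ\lambda$ is null-homotopic in $S_y$. This is (V2$'$).

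Finally assume (V2$'$), and let $\lambda=\lim\lambda_l$ be as in (V2). Choose $\eta$ such that $\lambda$ lies in $C_\eta$. The locally compact semialgebraic set $S_y$ is a neighborhood retract, so $S_y\cup O_{\eta,2\rho}$ retracts onto $S_y$ for small $\rho$. For large $l$, the loop $\lambda_l$ lies in $O_{\eta,\rho}$ and is homotopic there to $\lambda$. Thus $\lambda$ is null-homotopic in $S_y\cup O_{\eta,2\rho}$, hence in $S_y$.
\end{proof}

Sufficiency holds under weaker assumptions. Recall that a group is Hopfian if its surjective endomorphisms are injective. Call $x\in\hX_y$ a \textbf{Hopfian point} if, for small $\eps$, all components of all the $F_y(x,\eps)^{[i]}$ have Hopfian fundamental groups. The following is proved in Section \ref{Construction}.

\begin{proposition}\label{Sufficient}
Assume that {\rm(V1)} holds at every point of $\hX_y$, and that each point of $\hX_y$, with finitely many exceptions, satisfies {\rm(V2)} or is Hopfian. Then $y\notin D(f)$.
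\end{proposition}

\begin{proof}[Proof of Theorem \ref{Main}]
Lemma \ref{Necessary} and Proposition \ref{Sufficient} give $\Van(f)=D(f)$. By Proposition \ref{Arcs}(a), $B(f)=\overline{\Van(f)}$, so (i) and (iii) are equivalent. Clearly (i) implies (ii). If (ii) holds and $y\in U$, then $d(y,t)\to0$ as $t\to y$ along any algebraic curve, and in particular along any arc. By Proposition \ref{Arcs}(b), $y\notin D(f)$, which gives (iii).
\end{proof}

\begin{corollary}\label{NoLoops}
Suppose that each fibre over the open set $U$ has isolated singularities or complex dimension at most $3$. Then $f$ is locally trivial over $U$ if and only if {\rm(V1)} holds on $X_y\cup\{\infty\}$ for all $y\in U$.
\end{corollary}

\begin{proof}
It suffices to see that all but finitely many points are Hopfian. Manifold points are. If $\dim X_y\leqslant3$, then by Whitney regularity and (T1), for $x\in X_y$ outside a finite set we have $F_y(x,\eps)\cong\R^2\times cL$ with $L$ a compact polyhedron of dimension $\leqslant3$. The stratum through $x$ is contractible. Every other stratum is the product of $\R^3$ and a polyhedral homology manifold of dimension $\leqslant3$, which is a manifold. Its fundamental groups are finitely generated and residually finite \cite{AFW}, hence Hopfian.
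\end{proof}

\begin{corollary}\label{AtInfinity}
Let $\cS$ be a Whitney stratification of $X$, and suppose that over the open set $U$ the map $f$ is a submersion on each stratum. Then $f$ is locally trivial over $U$ if and only if {\rm(V1)} holds at $\infty\in\hX_y$ for all $y\in U$.
\end{corollary}

\begin{proof}
Near each $x\in f^{-1}(U)$, the map $f$ is topologically a projection \cite{Mather}. The proof of Lemma \ref{Necessary} uses the homeomorphisms $h$ only near $x$, so (V1) and (V2) hold at $x$.
\end{proof}

\begin{remark}
Corollary \ref{AtInfinity} contains \eqref{DJinclusion}, by a standard argument (cf.\ \cite{DRT}). Let $y\notin K(f,\cS)$. Then $(f,\|\cdot\|)$ is a submersion on the strata at all $z\in\C^n$ with $\|z\|$ large and $f(z)$ near $y$. Otherwise some stratum would contain a semialgebraic curve $z(u)$, with $\|z(u)\|=u\to\infty$ and $f(z(u))\to y$, along which $d\|\cdot\|=\xi\circ df$ on the stratum for a real covector $\xi$. The Rabier function $\nu:=\min_{\|\zeta\|=1}\|\zeta\circ df\|$ of that stratum would satisfy
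$$u\,\nu\leqslant u/\|\xi\|\leqslant u\,\|(f\circ z)'(u)\|\to0,$$
so $y$ would be an asymptotic critical value. The proper isotopy lemma, applied to $(f,\|\cdot\|)$, now gives (V1) at $\infty$. This last step applies equally under the $\rho$-regularity hypothesis of \cite{DB}.
\end{remark}

\begin{remark}\label{Strict}
Take the Brian\c con--Speder family \cite{BS},
$$X=\{x_3^5+tx_2^6x_3+x_1x_2^7+x_1^{15}=0\}\subset\C^4,\qquad f=t.$$
For small $t$, the fibres are weighted homogeneous with weights $(1,2,3)$ and have isolated singularities. Trivializing on the unit sphere and extending along the orbits of $\R_{>0}$ shows that $0\notin B(f)$. But Whitney regularity along the $t$-axis fails at the origin. The origin is thus a stratum of the canonical Whitney stratification \cite{Teissier}, and hence of every affine one. So $0\in K(f,\cS)$ for every $\cS$.
\end{remark}

\section{Construction of homeomorphisms between nearby fibres}\label{Construction}

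In this section we prove Proposition \ref{Sufficient}, whose hypotheses are in force. Fix an arc $\gamma$ at $y$. By Proposition \ref{Arcs}(b), it is enough to show that $d(y,\gamma(s))\to0$.

\subsection{The collapsing map}

Triangulate the compact semialgebraic set $\{(z,s):z\in\hX_{\gamma(s)}\}$ by a finite complex $\Sigma$ so that the function $g(z,s)=s$ is affine on simplices \cite[Theorem 4.5]{Coste}. Let $\Sigma_0$ and $\Sigma_+$ be the full subcomplexes spanned by the vertices where $g=0$ and $g>0$ respectively. Put $Q:=|\Sigma_0|=\hX_y$ and
$$P:=\{(a,b)\in|\Sigma_0|\times|\Sigma_+|:\ a,b\text{ lie in a common simplex of }\Sigma\}.$$
These are compact polyhedra, on which we use the metrics of a linear realization. The \textbf{collapsing map} $r:P\to Q$ is $r(a,b)=a$. For small $s>0$, the formula
$$\theta_s(a,b)=\Big(1-\frac{s}{g(b)}\Big)a+\frac{s}{g(b)}\,b$$
defines a homeomorphism $\theta_s:P\to\hX_{\gamma(s)}$, and $\theta_s\to r$ uniformly as $s\to0$. If $u:P\to Q$ is a homeomorphism close to $r$, then $\theta_s\circ u^{-1}$ moves points little for small $s$. So we have to prove that \emph{$r$ is a uniform limit of homeomorphisms}.

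\begin{lemma}\label{Cone}
Let $q\in Q^{[j]}$ and let $O$ be a neighborhood of $q$ in $Q$. There is an open set $\Omega$ with $r^{-1}(q)\subset\Omega\subset r^{-1}(O)$ which is an open cone, has its vertex in $P^{[j]}$, and misses $P^{j-1}$. In particular, $r$ is onto and $r(P^i)\subset Q^i$ for all $i$.
\end{lemma}

\begin{proof}
Take $\Omega=\Omega(\eps):=\theta_s^{-1}(F_{\gamma(s)}(q,\eps))$ with $0<s\ll\eps\ll1$. By (V1) it is homeomorphic to the cone $F_y(q,\eps)$, which misses $Q^{j-1}$. As $\Omega\ne\emptyset$, the compact set $r(P)$ is dense in $Q$.
\end{proof}

Call a compact set $C\subset Q$ \textbf{shrinkable} if for each $\eta>0$ there is a homeomorphism $h$ of $P$ such that $r\circ h$ is $\eta$-close to $r$ and $\diam h(r^{-1}(q))<\eta$ for all $q\in C$. The next lemma is Bing's criterion, with its usual proof by Baire category.

\begin{lemma}\label{Bing}
If $Q$ is a countable union of shrinkable sets, then $r$ is a uniform limit of homeomorphisms.
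\end{lemma}

\begin{proof}
Let $\mathcal E$ be the uniform closure of the set of maps $r\circ h_0^{-1}$, where $h_0$ is a homeomorphism of $P$. It is a complete metric space of surjections. For shrinkable $C$ and $\eta>0$, the maps in $\mathcal E$ whose fibres over $C$ have diameter less than $\eta$ form an open set, by compactness. This set is dense: for suitable shrinking homeomorphisms $h$, it contains $r\circ h^{-1}\circ h_0^{-1}$, which is close to $r\circ h_0^{-1}$. By Baire's theorem, injective maps are dense in $\mathcal E$.
\end{proof}

Every point $q$ is shrinkable: take $\Omega$ as in Lemma \ref{Cone} with $O$ small, and squeeze $r^{-1}(q)$ towards the vertex by a compactly supported radial homeomorphism of $\Omega$. It remains to prove that \emph{compact subsets of open simplices of $\Sigma_0$ of positive dimension are shrinkable}.

\subsection{The structure along a simplex}

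Let $\sigma\in\Sigma_0$ have dimension $k\geqslant1$, interior $\mathring\sigma\subset Q^{[j]}$, link $L$ and open star $U_\sigma$ in $\Sigma_0$. Writing the points of $U_\sigma$ as $(1-\tau)z+\tau l$, with $z\in\mathring\sigma$, $l\in L$ and $0\leqslant\tau<1$, we get $U_\sigma=\mathring\sigma\times cL$. Choose a point $q\in\mathring\sigma$ which satisfies (V2) or is Hopfian. Identify $(\R^k,0)$ with $(\mathring\sigma,q)$ by a uniformly continuous homeomorphism $\R^k\to\mathring\sigma$.

For given $b$, whether $(a,b)\in P$ depends only on the open simplex containing $a$. So, with $N:=r^{-1}(\{q\}\times cL)$, we have
$$r^{-1}(U_\sigma)=\R^k\times N,\qquad r(z,p)=(z,r(p)).$$
Regard $\tau$ as a function on $N$. For the same reason, $\{\tau>0\}\subset N$ is a product $\Lambda\times(0,1)$ with $\Lambda$ a compact polyhedron. For $0<\kappa\leqslant1$, the \textbf{scaling} $\tau\mapsto\kappa\tau$ is an open embedding of $N$ into itself, which fixes $\{\tau=0\}=r^{-1}(q)$ and does not increase distances.

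The intrinsic strata are invariant under translations of $\R^k$ and under scalings. We may therefore define $N_i$ and $M_i$ by
$$(\R^k\times N)^i=\R^k\times N_i,\qquad M_i:=N_i\setminus N_{i-1},$$
and $N_i\cap\{\tau>0\}=\Lambda_i\times(0,1)$ for a subpolyhedron $\Lambda_i\subset\Lambda$. By Lemma \ref{Cone}, $N_{j-1}=\emptyset$. For $A\subset N$ and $0\leqslant a<1$, write $A(a):=A\cap\{\tau\leqslant a\}$. The sets $N_i(a)$ are compact polyhedra.

\begin{lemma}\label{Contraction}
For $0<a<1$ there is a homotopy $H_u:N(a)\to N(a)$, $0\leqslant u\leqslant1$, from the identity to a constant map with value in $N_j$, such that $H_u(M_i(a))\subset M_i(a)$ for all $i$ and all $u<1$. In particular, $N_j(a)$ and $N_j$ are contractible.
\end{lemma}

\begin{proof}
Take $\Omega\subset\R^k\times N$ as in Lemma \ref{Cone}. Deform $\{0\}\times N(a)$ into $\Omega$ by scalings, and then contract $\Omega$ radially to its vertex. Strata are preserved until the last moment. Compose this homotopy with the retraction $\R^k\times N\to N(a)$ which forgets $z$ and replaces $\tau$ by $\min(\tau,a)$.
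\end{proof}

Let $i>j$ with $M_i\ne\emptyset$. Triangulate $N_i(\frac14)$ so that $N_{i-1}(\frac14)$ is a full subcomplex and $\{\tau=\frac14\}$ is a subcomplex. Let $\phi$ be the simplicial function equal to $0$ at the vertices in $N_{i-1}$ and to $1$ at the others. Extend it to $N_i$ so that it does not depend on $\tau$ for $\tau\geqslant\frac14$. Then $\phi^{-1}(0)=N_{i-1}$. The join lines trivialize $\phi$ over $(0,1)$, and we extend this trivialization so that it preserves $\tau$ where $\tau\geqslant\frac14$. For $\frac14<a<1$, set
$$W:=N_i(a)\cap\{\phi\geqslant\tfrac12\},\qquad W_0:=W\cap\{\phi=\tfrac12\},\qquad W_1:=W\cap\{\tau=a\}.$$
The inclusions
\begin{equation}\label{Models}
W\subset M_i(a)\subset M_i,\qquad W_0\subset M_i(a)\cap\{\phi\leqslant\tfrac12\},\qquad W_1\subset M_i\cap\{\tau>0\}
\end{equation}
are homotopy equivalences.

\begin{lemma}\label{Cobordism}
The space $T^k\times W$ is a compact $i$-manifold. Its boundary is the union of the manifolds $T^k\times W_0$ and $T^k\times W_1$, which meet in their common boundary. The inclusions of $W_0$ and $W_1$ in $W$ are homotopy equivalences.
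\end{lemma}

\begin{proof}
\emph{Step 1.} The spaces
$$W\setminus(W_0\cup W_1),\quad (W_0\setminus W_1)\times\R,\quad (W_1\setminus W_0)\times\R,\quad (W_0\cap W_1)\times\R^2$$
embed as open subsets of $M_i$, and $\R^k\times M_i$ is a manifold. So the four polyhedra occurring here are homology manifolds, and their products with $T^k$ are manifolds by (T3). Near the last three, $W$ is their product with a half-line or a quadrant. This proves the assertions on $T^k\times W$.

\emph{Step 2.} The homotopy $H_u$ preserves $N_i(a)$ and $N_{i-1}(a)$, and ends in $N_{i-1}$. By compactness, there is $b\in(0,\frac12)$ such that $\phi\circ H_u\leqslant\frac12$ on $\{\phi\leqslant b\}$ for all $u$. There is also $u_0<1$ such that $\phi\circ H_{u_0}\leqslant\frac12$ on all of $N_i(a)$. Consider a map of a disc of any dimension into $M_i(a)$, with boundary in $\{\phi\leqslant\frac12\}$. Push its boundary into $\{\phi\leqslant b\}$ along the join lines, and then apply $H_u$ for $u\leqslant u_0$. This deforms it, as a map of pairs, into $M_i(a)\cap\{\phi\leqslant\frac12\}$. By \eqref{Models} and Whitehead's theorem, $W_0\subset W$ is a homotopy equivalence.

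\emph{Step 3.} Apply Poincar\'e--Lefschetz duality to each component of $T^k\times W$, with coefficients in the group ring of its fundamental group. By Step 2, the universal cover of each component of $W$ has zero homology relative to the preimage of $W_1$. Hence $W_1\subset W$ is bijective on components and surjective on fundamental groups, and it is a homotopy equivalence if it is also injective on fundamental groups.

\emph{Step 4.} For open $O\subset Q$ and any $i$, put
$$S(O):=P^{[i]}\cap r^{-1}(O),\qquad E(O):=P^{[i]}\cap r^{-1}(O^{[i]}).$$
We claim that
\begin{equation}\label{CE}
r:E(U_\sigma)\to U_\sigma^{[i]}\ \text{ is a weak equivalence.}
\end{equation}
Indeed, the target is covered by the contractible open sets $U_{\sigma'}\cap Q^i$, where $\sigma'\supseteq\sigma$ and $\mathring\sigma'\subset Q^{[i]}$. This cover is closed under non-empty intersections. Since $r(P^i)\subset Q^i$, the preimage of $U_{\sigma'}\cap Q^i$ is the lowest stratum of $r^{-1}(U_{\sigma'})$. It is contractible by Lemma \ref{Contraction} for $\sigma'$. So (T6) gives \eqref{CE}.

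\emph{Step 5.} We now prove the lemma by decreasing induction on $\dim\sigma\geqslant1$, together with the assertion that
\begin{equation}\label{ES}
E(U_\sigma)\subset S(U_\sigma)\ \text{ is a weak equivalence for every } i.
\end{equation}
If $i\leqslant j$ or $M_i=\emptyset$, the two sets coincide. Otherwise, let $U^*:=U_\sigma\setminus\mathring\sigma$. It is covered by the stars $U_{\sigma'}$ with $\sigma'\supsetneq\sigma$, and $E(U_\sigma)=E(U^*)$. By induction and (T6), $E(U^*)\subset S(U^*)$ is a weak equivalence. By \eqref{Models}, the inclusion $S(U^*)\subset S(U_\sigma)$ is equivalent to $W_1\subset W$. In view of Step 3, both assertions follow once we know that $E(U_\sigma)\subset S(U_\sigma)$ is injective on fundamental groups.

Suppose that $q$ satisfies (V2). Take $\eps$ small, with $F_y(q,2\eps)\subset U_\sigma$. Let $\lambda$ be a loop in $E(U_\sigma)$ bounding a singular disc in $S(U_\sigma)$. Scalings and dilations of $\R^k$ preserve both sets, so we may assume that the disc lies over $F_y(q,\eps/2)$. For small $s$, the loops $\theta_s\circ\lambda$ are then null-homotopic in $F_{\gamma(s)}(q,\eps)^{[i]}$, and they converge to $r\circ\lambda$. By (V2), $r\circ\lambda$ is null-homotopic in $U_\sigma^{[i]}$. By \eqref{CE}, $\lambda$ is null-homotopic in $E(U_\sigma)$.

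Suppose instead that $q$ is Hopfian. With $\eps$ as before, choose a neighborhood $U':=\{\|z\|<\kappa,\ \tau<\kappa\}\subset F_y(q,\eps/2)$, then $\eps'$ with $F_y(q,2\eps')\subset U'$, and then $s$ small. In the notation of the proof of Lemma \ref{Cone},
$$\Omega(\eps')^{[i]}\subset S(U')\subset\Omega(\eps)^{[i]}\subset S(U_\sigma).$$
The composite of the first two inclusions is a homotopy equivalence by \eqref{Collar}, which used only Hardt's theorem. So is the composite of the last two, by the product structure. Hence all three inclusions are equivalences, and $S(U_\sigma)\simeq F:=F_y(q,\eps)^{[i]}$ by (V1). Also $E(U_\sigma)\simeq F$, by \eqref{CE} and (T1). Our inclusion thus yields a self-map of $F$ which, by Step 3, permutes the finitely many components and is onto on fundamental groups. Some iterate preserves each component, and is injective on fundamental groups by the Hopf property. Then so is the map itself.
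\end{proof}

Since $P\cong\hX_{\gamma(s)}$ and $i>j\geqslant k\geqslant1$, the integer $i$ is even. If $i\geqslant6$, then (T5) applies to $T^k\times W$. If $i\leqslant4$, then $W$ is itself a manifold, of dimension $i-k\leqslant3$, and (T5) applies to $W$. In both cases $T^k\times W\cong T^k\times W_0\times[\frac12,1]$, by a homeomorphism which is the identity on $T^k\times W_0$. Removing $T^k\times W_1$ and adding the part where $0<\phi\leqslant\frac12$, we obtain
\begin{equation}\label{Product}
T^k\times(M_i\cap\{\tau<a\})\cong T^k\times(W_0\setminus W_1)\times(0,1),
\end{equation}
where the last coordinate equals $\phi$ wherever either of them is at most $\frac12$.

\subsection{Shrinking along a simplex}

An \textbf{$\eta$-move} is a compactly supported homeomorphism of $\R^k\times N$ which changes the $\R^k$-coordinate by less than $\eta$. We write $\pr$ for the projection to $N$.

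\begin{lemma}\label{Unwrap}
Let $e\in\I(T^k\times M_i)$, let $C\subset\R^k$ be compact and let $\eta>0$. There are $\ell>0$ and an $\eta$-move $h$, equal to the identity on $\R^k\times N_{i-1}$, such that
$$\pr h(z,p)=\pr e(\ell z,p)\qquad\text{for } z\in C,\ p\in M_i.$$
\end{lemma}

\begin{proof}
The manifold $T^k\times M_i$ is the $i$-th intrinsic stratum of $T^k\times N$. Cover it by $i$-charts $\R^i\times cL'$ of $T^k\times N$, each meeting $T^k\times N_i$ exactly in its axis $\R^i\times\{v\}$ and each projecting into an open ball of radius $\frac14$ in $T^k$. By (T2), $e=e_1\circ\cdots\circ e_w$, where $e_\mu$ is the end of an isotopy $e_{\mu,u}$ with compact support in one such axis. Extend $e_\mu$ to the chart by applying $e_{\mu,\max(0,1-2u)}$ to the factor $\R^i$ at cone level $u$, and by the identity outside the chart. The extension fixes $T^k\times N_{i-1}$, and has compact support in $\Delta_\mu\times N$ for a ball $\Delta_\mu$ of radius $\frac14$.

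Take $\ell>w/\eta$. Let $\widetilde e_\mu$ act as $e_\mu$ over each of the finitely many lifts of $\Delta_\mu$ to $\R^k$ which meet the $w$-neighborhood of $\ell C$, and as the identity elsewhere. It is a $1$-move. So $\widetilde e_1\circ\cdots\circ\widetilde e_w$ is a $w$-move, and it covers $e$ on $\ell C\times M_i$. Its conjugate by $(z,p)\mapsto(\ell z,p)$ is the required $h$.
\end{proof}

\begin{lemma}\label{Shrink}
Let $i\geqslant j$, let $A\subset N_i$ and $C\subset\R^k$ be compact, and let $\eta>0$. There is an $\eta$-move $h$ with $\diam h(\{z\}\times A)<\eta$ for all $z\in C$.
\end{lemma}

\begin{proof}
We use induction on $i$. Let $i=j$. We may assume that $A=N_j(a)$ with $a>0$. By Lemma \ref{Unwrap}, it suffices to find $e\in\I(T^k\times N_j)$ making all the sets $e(\{z\}\times A)$ as small as we please. The polyhedron $A$ is a homology manifold with collared boundary $\Lambda_j$, and it is contractible by Lemma \ref{Contraction}. If $\dim A\leqslant3$, then $A$ is a ball and $N_j$ is a Euclidean space, so the assertion is clear.

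If $\dim A\geqslant4$, then $j\geqslant5$. By duality $\Lambda_j$ has the homology of a sphere, so $N_j/A\cong c\Lambda_j$ is a polyhedral homology manifold. By (T3), $Y:=T^k\times(N_j/A)$ is a manifold. By (T4), the quotient map $\pi:T^k\times N_j\to Y$ is a uniform limit of homeomorphisms. Let $C'$ be a compact neighborhood of $\pi(T^k\times A)$. If homeomorphisms $g_1,g_2$ are close enough to $\pi$, then both map $T^k\times A$ into $C'$, and by (T2) the map $g_2g_1^{-1}$ agrees on $C'$ with some $e'\in\I(Y)$. Then $e:=g_1^{-1}e'g_1$ equals $g_1^{-1}g_2$ on $T^k\times A$. Fix $g_1$ and let $g_2$ tend to $\pi$. The diameters of the sets $e(\{z\}\times A)$ tend to $0$ uniformly, as required.

Now let $i>j$; we may assume that $M_i\ne\emptyset$. Choose $a\in(\frac14,1)$ with $\tau<a$ on $A$. By induction, there is an $\frac\eta2$-move $h_1$ such that $\diam h_1(\{z\}\times N_{i-1}(a))<\frac\eta2$ for $z\in C$. By uniform continuity, there is $\delta\in(0,\frac\eta2)$ such that $h_1$ maps the $2\delta$-neighborhood of each of these sets $\{z\}\times N_{i-1}(a)$ to a set of diameter less than $\eta$. Choose $b\in(0,\frac12)$ so that $N_i(a)\cap\{\phi<b\}$ lies within $\delta$ of $N_{i-1}(a)$.

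The set $T^k\times(A\cap\{\phi\geqslant b\})$ is a compact subset of the product \eqref{Product}. Slide it into $\{\phi<b\}$ along the last factor, by a compactly supported isotopy which never increases the last coordinate. This gives $e\in\I(T^k\times M_i)$ with
$$e\big(T^k\times(A\cap M_i)\big)\subset\{\phi<b,\ \tau<a\}.$$
Lemma \ref{Unwrap} turns $e$ into a $\delta$-move $h_2$ which carries $\{z\}\times A$ into the $2\delta$-neighborhood of $\{z\}\times N_{i-1}(a)$ for each $z\in C$. Take $h=h_1\circ h_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Sufficient}]
Let $C\subset\mathring\sigma=\R^k$ be compact. The fibre of $r$ over $z\in C$ is $\{z\}\times N(0)$. Apply Lemma \ref{Shrink} with $i=\dim P$ and $A=N(0)$. Conjugate the resulting move by the scaling with ratio $\kappa$, so that its support lies in $\{\tau<\kappa\}$, and extend it to $P$ by the identity. As $\eta$ and $\kappa$ tend to $0$, this homeomorphism makes the fibres over $C$ arbitrarily small and changes $r$ arbitrarily little. So $C$ is shrinkable.

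The polyhedron $Q$ is the union of its vertices and countably many such sets $C$. By Lemma \ref{Bing}, $r$ is a uniform limit of homeomorphisms, which is what we had to prove.
\end{proof}

\section{Algebraicity of the bifurcation set}\label{Alg}

Let $\F\subset\C$ be the algebraic closure of the field generated by the coefficients of $f$ and of a finite system of equations of $X$. It is a countable field.

\begin{theorem}\label{Algebraic}
For every polynomial map $f:X\to\C^m$ on an affine variety, $B(f)$ is a nowhere dense algebraic subset of $\C^m$, defined over $\F$.
\end{theorem}

We first use Theorem \ref{Main} to obtain finiteness, and then complex curves to obtain complex equations.

\begin{lemma}\label{Semialgebraic}
The set $D(f)$ is semialgebraic.
\end{lemma}

\begin{proof}
By Lemma \ref{Necessary} and Proposition \ref{Sufficient}, $y\notin D(f)$ if and only if (V1) and (V2$'$) hold at all $x\in\hX_y$. By the Tarski--Seidenberg theorem, it suffices to express these conditions by first-order formulas in semialgebraic relations.

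By (H), applied to the pairs $(\hX_t,\{z\})$, the sets $\hX_t^{[i]}$ form a semialgebraic family. Hence so do the tuples $(S_t,S_y,O_{\eta,\rho},O_{\eta,2\rho})$. The statement on loops in (V2$'$) is a topological property of this tuple, so by (H) it is a semialgebraic relation in $(x,y,t,\eps,\eta,\rho)$. This settles (V2$'$).

Again by (H), the set $\mathcal B$ of all $(x,y,t,\eps)$ with $F_t(x,\eps)\not\cong F_y(x,\eps)$ is semialgebraic. We claim that (V1) fails at $x\in\hX_y$ if and only if
$$\exists\,\eps_0>0\ \ \forall s\in(0,\eps_0)\ \ \exists\,t\in\B(y,s)\ \ \forall\eps\in[s,\eps_0]:\quad(x,y,t,\eps)\in\mathcal B.$$
If the formula holds, choose $t=\gamma(s)$ semialgebraically. This function is continuous for small $s$ and gives an arc violating (V1). Conversely, if $\gamma$ violates (V1), then $(x,y,\gamma(s'),\eps)\in\mathcal B$ for all $(\eps,s')$ in a region \eqref{Region}. Given $s$, take $t=\gamma(s')$ with $s'$ small and less than the minimum of $\psi$ on $[s,\eps_0]$.
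\end{proof}

\begin{lemma}\label{Spread}
Every $y\in D(f)$ lies in an algebraic set $V\subset\overline{D(f)}$ defined over $\F$.
\end{lemma}

\begin{proof}
Consider triples $(C,o,\varphi)$, where $C$ is a smooth algebraic curve, $o\in C$, and $\varphi:C\to\C^m$ is a morphism. Call such a triple \textbf{bad} if $d(\varphi(o),\varphi(u))$ does not tend to $0$ as $u\to o$. This property depends only on the topological type, over a neighborhood of $o$, of the pulled back family $X\times_{\C^m}C\to C$. Indeed, an equivalence extends to the compactified fibres, and there it is uniformly continuous over a compact neighborhood of $o$.

By Proposition \ref{Arcs}(b), there is an arc with $d(y,\gamma(s))\not\to0$. Normalizing an algebraic curve which contains its germ, we get a bad triple with $\varphi(o)=y$. After shrinking $C$, we may assume that it is affine and carries an \'etale function $\zeta$ with $\zeta^{-1}(0)=\{o\}$.

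These data are defined over a finitely generated $\F$-subalgebra of $\C$. This algebra is the coordinate ring of an irreducible variety $A$ over $\F$, and its inclusion in $\C$ is a complex point $a_0$ lying in every non-empty open subvariety of $A$ defined over $\F$. We may replace $A$ by such subvarieties at will. We obtain a variety $\mathcal C$, morphisms $\pi:\mathcal C\to A$, $\Phi:\mathcal C\to\C^m$, $\zeta:\mathcal C\to\C$ and a section $o$ of $\pi$, all over $\F$, which give back our triple at $a_0$. We may assume that $A$ is smooth, $(\zeta,\pi)$ is \'etale, and $\zeta^{-1}(0)=o(A)$.

Let
$$Z:=\{(z,u)\in X\times\mathcal C:\ f(z)=\Phi(u)\}\subset\PP^n\times\mathcal C.$$
Choose a Whitney stratification of $\PP^n\times\mathcal C$ in which $Z$ and $\{\zeta=0\}$ are unions of strata. The Whitney conditions are algebraic \cite{Teissier,DJ}, so it can be chosen over $\F$. Let $p$ be the projection to $\mathcal C$. By generic smoothness, $p$ is submersive on all strata outside the preimage of a nowhere dense closed subvariety of $\mathcal C$ defined over $\F$. Since $o(A)$ is an irreducible divisor, we can shrink $A$ so that the components of this subvariety other than $o(A)$ miss $o(A)$. Shrinking again, we make the strata in $\{\zeta=0\}$ submersive over $A$. So, near $o(A)$, the proper map $p$ sends each stratum submersively into $o(A)$ or into its complement.

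There $p$ satisfies Thom's condition. For two strata over the same stratum of $\mathcal C$, this follows from Whitney's condition (a). Let $S\subset\{\zeta\ne0\}$ and $S'\subset\{\zeta=0\}$ be strata. By \cite{BMM}, a Whitney stratification compatible with $\{\zeta=0\}$ satisfies Thom's condition for the function $\zeta$. That is, any limit $\mathcal T$ of the spaces $\ker d(\zeta|_S)$ at a point of $S'$ contains the tangent space of $S'$. Thus $\mathcal T$ projects onto the tangent space of $A$. It follows that the spaces $\ker d(p|_S)$ converge to $\mathcal T\cap\ker d(\pi\circ p)$, which contains $\ker d(p|_{S'})$.

Thom's second isotopy lemma \cite{Mather} says that a proper Thom map is locally topologically trivial along any proper stratified submersion of its target. Apply it to $p$ and $\pi$ over a small tube $\{|\zeta|\leqslant\delta\}$ around $o(A')$, where $A'$ is a small neighborhood of a point of $A$, with $\{|\zeta|=\delta\}$ as an extra stratum. We see that the topological type of $Z_a\to\mathcal C_a$ near $o(a)$ is locally constant in $a$. The set of complex points of $A$ is connected and contains $a_0$, so all triples in the family are bad. Hence $\Phi(o(A))\subset D(f)$. This set is constructible over $\F$ and contains $y$, and its closure is the required $V$.
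\end{proof}

\begin{proof}[Proof of Theorem \ref{Algebraic}]
By Lemma \ref{Semialgebraic}, $D(f)$ is a finite union of connected real analytic submanifolds $Y_1,\dots,Y_l$. Since $\F$ is countable, Lemma \ref{Spread} covers $D(f)$ by countably many algebraic sets contained in $\overline{D(f)}$. By Baire's theorem, one of them, say $V_\mu$, contains a non-empty open subset of $Y_\mu$. By analytic continuation, it contains $Y_\mu$. Therefore
$$D(f)\subset V_1\cup\dots\cup V_l\subset\overline{D(f)},$$
and $B(f)=V_1\cup\dots\cup V_l$ by Proposition \ref{Arcs}(a). This set is nowhere dense by Hardt's theorem.
\end{proof}

\end{document}
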